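\documentclass[11pt]{article}
\usepackage[a4paper,total={6in,8.5in}]{geometry}
\usepackage{amsmath,amssymb,amsthm,times}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bm}{\boldsymbol{\mu}}
\newcommand{\SW}{\mathrm{SW}}
\newcommand{\BM}{\mathrm{BM}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{On definite lattices bounded by knot surgeries of arbitrary genus\\
and non-abelian monopoles}
\author{Claude}
\date{Autonomous unpublished manuscript}

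\begin{document}
\maketitle

\begin{abstract}
Suppose $+1$ surgery on a knot of slice genus $g$ bounds a smooth definite
4-manifold. We show that, up to diagonal summands, the intersection form is the
orthogonal complement of a Cremona reduced class of square $1$ and arithmetic
genus at most $g$ in a rational surface. This gives an explicit finite list of
candidates in every genus, and the sharp bound $4g+4$ on the rank. We determine
exactly which lattices occur in genus 3 and 4, and which are bounded by
$-\Sigma(3,4,11)$ and $-\Sigma(2,7,13)$. The proof uses monopoles with structure
group $U(2)\times U(1)$. Our 4-manifolds are assumed to have torsion-free homology.
\end{abstract}

\section{Introduction}\label{sec:intro}

Donaldson proved that a definite intersection form of a smooth closed 4-manifold
is diagonal \cite{donaldson}. When the 4-manifold has a homology 3-sphere as
boundary, other lattices appear, and one would like to list them. Fr\o yshov did
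so for the Poincar\'e sphere \cite{froyshov-thesis}. Scaduto \cite{scaduto}
treated $+1$ surgery on all knots of slice genus at most 2, using instantons with
$\Z/2^k$ coefficients: apart from diagonal summands, only $E_8$ and $\Gamma_{12}$
occur. Golla and Scaduto \cite{gs} studied other integer surgeries in this range,
and constructed examples of higher genus from algebraic curves. In this article
we show that rational surfaces govern the problem in every genus.

A positive definite unimodular lattice is $L\oplus\langle+1\rangle^m$ for a unique
lattice $L$ without vectors of square 1, its \emph{reduced part}. We say that $L$
\emph{occurs in genus $g$} if it is the reduced part of the form of a smooth,
compact, oriented, positive definite 4-manifold with torsion-free homology, whose
boundary is homology cobordant to $+1$ surgery on a knot of slice genus at most
$g$. Negative definite forms with such a boundary are diagonal, as one sees by
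attaching the reversed trace of the surgery and applying Donaldson's theorem.

Let $h,e_1,\dots,e_n$ be the usual basis of $H_2(\CP^2\#n\overline{\CP}{}^2)$, and
write $(a;b_1,\dots,b_n)$ for $ah-\sum b_ie_i$. Such a class $C$ is
\emph{Cremona reduced} if
\[
 b_1\geqslant\dots\geqslant b_n\geqslant0,\qquad a\geqslant b_1+b_2+b_3 .
\]
Its arithmetic genus is
\[
 \gamma(C)=\tfrac12(a-1)(a-2)-\sum\tfrac12b_i(b_i-1).
\]
If $C^2=1$, then $C^\perp$ with the sign of the form reversed is a positive
definite unimodular lattice $\cL(C)$ of rank $n$. Our main result is the following.

\begin{theorem}\label{thm:main}
If $L$ occurs in genus $g\geqslant1$, then $L$ is the reduced part of $\cL(C)$ for
a Cremona reduced class $C$ with $C^2=1$ and $\gamma(C)\leqslant g$.

Conversely, suppose that a class $C$ of square $1$ in
$\CP^2\#n\overline{\CP}{}^2$ is represented by a smooth connected surface of genus
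$g$ which meets an embedded sphere transversely in one point. Then the reduced
part of $\cL(C)$ occurs in genus $g$.
\end{theorem}

Let $\Gamma_{4k}$ be the lattice generated by the root lattice $\mathsf D_{4k}$ and
$(\frac12,\dots,\frac12)$. Surgery with coefficient $+1$ on the $(2,2g+1)$ torus
knot bounds a plumbing with form $\Gamma_{4g+4}$ \cite[\S4]{scaduto}. This example
is extremal.

\begin{theorem}\label{thm:rank}
If $L$ occurs in genus $g\geqslant1$, then either $\operatorname{rank}L\leqslant3g+6$,
or $L=\Gamma_{4j+4}$ for some $1\leqslant j\leqslant g$. In particular
$\operatorname{rank}L\leqslant4g+4$, with equality only for $\Gamma_{4g+4}$.
\end{theorem}

These are smooth analogues of the bounds of Castelnuovo and Hartshorne
\cite{hartshorne} on the self-intersection of a curve in an algebraic surface. In
low genus we obtain complete lists. Lattices other than $\Gamma_{4k}$ are named by
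their root systems, as in \cite[Ch.~16]{cs}.

\begin{theorem}\label{thm:low}
The nonzero reduced lattices that occur in genus 3 are exactly
\[
 E_8,\qquad\Gamma_{12},\qquad E_7^2,\qquad A_{15},\qquad\Gamma_{16}.
\]
Those that occur in genus 4 are exactly these five together with
\[
 E_8^2,\qquad D_8^2,\qquad A_{11}E_6,\qquad A_{17}A_1,\qquad\Gamma_{20}.
\]
\end{theorem}

The Brieskorn spheres $-\Sigma(3,4,11)$ and $-\Sigma(2,7,13)$ are $+1$ surgeries on
the $(3,4)$ and $(2,7)$ torus knots. The former was proposed in \cite{scaduto} as
the next case to be settled.

\begin{corollary}\label{cor:brieskorn}
The nonzero reduced parts of the forms of smooth definite 4-manifolds with
torsion-free homology and boundary $-\Sigma(3,4,11)$ are exactly $E_8$,
$\Gamma_{12}$, $E_7^2$ and $A_{15}$. For $-\Sigma(2,7,13)$ they are exactly these
four and $\Gamma_{16}$.
\end{corollary}

The correction term inequality \cite{os} gives a lower bound for the genus which
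is at most linear in the rank. For a typical lattice the genus is much larger.

\begin{theorem}\label{thm:count}
The number of reduced lattices that occur in genus $g$ is at most
$\exp(O(\sqrt g))$. Consequently there is $c>0$ such that, among positive definite
unimodular lattices of rank $n$, the proportion whose reduced part occurs in genus
at most $c\,n^4(\log n)^2$ tends to zero.
\end{theorem}

Two limitations should be noted. We exclude all torsion, whereas \cite{scaduto}
excludes only 2-torsion. Also, for $g\geqslant5$ we do not decide whether every
candidate in Theorem \ref{thm:main} is realized.

Theorem \ref{thm:main} comes from a genus bound which holds for every smooth
structure on a homology rational surface. For the standard structure this bound is
due to B.-H.~Li and T.-J.~Li \cite{lili}, extending the Thom conjecture \cite{km}.
Bounds valid for all smooth structures were found by Strle \cite{strle} and by Dai,
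Ho and Li \cite{dhl}. They are most effective when $n\leqslant9$, a range in which
the only nonzero reduced lattice is $E_8$.

To treat all $n$ we prove an inequality for \emph{pairs} of classes with nonzero
Seiberg--Witten invariant. It yields a canonical class and a version of Mori's cone
theorem. The inequality is proved with a cobordism of non-abelian monopoles, a
method introduced by Pidstrigach and Tyurin \cite{pt} and by Okonek and Teleman
\cite{ot}, and developed by Feehan and Leness \cite{fl1,fl2}. Our equations are
built from the moment map of the $A_3$ quiver with dimension vector $(1,2,1)$,
cf.\ \cite{nakajima}, and carry a large perturbation in the manner of Taubes
\cite{taubes}. As with the extremal vectors in \cite{froyshov-inequality,scaduto},
the topological data are chosen so that only reducibles of top level need to be
counted. No gluing theory is used.

\medskip
\textbf{Outline.} Section \ref{sec:ineq} states the two inequalities on which
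everything rests. We deduce Theorems \ref{thm:main}, \ref{thm:rank} and
\ref{thm:count} in Section \ref{sec:any}, and Theorem \ref{thm:low} and Corollary
\ref{cor:brieskorn} in Section \ref{sec:low}. Section \ref{sec:canonical} derives
the first inequality from the second. The second is proved in Section
\ref{sec:monopoles}.

\section{The inequalities}\label{sec:ineq}

Let $M$ be a smooth, closed, connected, oriented 4-manifold with $H_1(M;\Z)=0$ and
$b_2^+(M)=1$. We identify $H=H^2(M;\Z)$ with $H_2(M;\Z)$, and write $n+1$ for its
rank. Let $\cP\subset H\otimes\R$ be the closure of one component of
$\{x^2>0\}$. Any two elements of $\cP$ pair non-negatively, and positively if one
is interior and the other nonzero. A \emph{standard basis} of $H$ is an orthogonal
basis $h,e_1,\dots,e_n$ with $h\in\cP$, $h^2=1$ and $e_i^2=-1$. Its canonical class
is $\kappa_0=-3h+\sum e_i$. Thus
\[
 2\gamma(C)-2=C^2+\kappa_0\cdot C .
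\]

\begin{theorem}\label{thm:genus}
Suppose $H$ is odd and $n\geqslant3$. Let $\Sigma\subset M$ be a smooth, connected,
oriented surface of genus $g\geqslant1$ with $[\Sigma]\in\cP$ and $[\Sigma]^2>0$.
Then there is a standard basis in which $C=[\Sigma]$ is Cremona reduced and
$\gamma(C)\leqslant g$.
\end{theorem}

We identify spin$^c$ structures with characteristic vectors $k\in H$. The
Seiberg--Witten moduli space for $k$ has expected dimension
\[
 d(k)=(k^2-9+n)/4,
\]
an even integer. There are two chambers. Let $\SW^+(k)$ be the invariant in the
chamber which contains the small perturbations when $k\cdot[\omega]<0$. Here
$\omega$ is the self-dual harmonic form with $[\omega]\in\cP$. Set
\[
 \cS=\{k:\ \SW^+(k)\neq0\}.
\]
We use the following standard facts.
\begin{itemize}
\item[(S1)] If $k\in\cS$ then $d(k)\geqslant0$.
\item[(S2)] If $d(k)\geqslant0$ then $k\in\cS$ or $-k\in\cS$.
\item[(S3)] If $k\in\cS$, and $\Sigma$ is a connected surface of genus $g\geqslant1$
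with $[\Sigma]\in\cP$ and $[\Sigma]^2>0$, then
$[\Sigma]^2-k\cdot[\Sigma]\leqslant2g-2$.
\item[(S4)] For $x$ in the interior of $\cP$ and $c\in\R$, only finitely many
$k\in\cS$ have $k\cdot x\leqslant c$.
\end{itemize}
The second is the wall-crossing formula \cite{km} combined with charge conjugation.
The third is the adjunction inequality: one blows up $[\Sigma]^2$ points of
$\Sigma$ \cite{fs} and stretches along the resulting surface of square zero
\cite{km}. For the fourth, (S1) and (S3) show that every limiting direction of
$\cS$ lies in $\cP$, and so pairs positively with $x$.

\begin{theorem}\label{thm:pair}
Let $k_1,k_2\in\cS$ and $\xi\in H$. Suppose that $v\cdot(v+\xi)<0$ for every
nonzero $v\in H$ such that both $k_1+2v$ and $k_2-2v$ lie in $\cS$. Then
\[
 \xi\cdot(k_1-k_2)\;\geqslant\;d(k_1)+d(k_2).
\]
\end{theorem}

For example, take $M=\CP^2$, $k_1=3h$, $k_2=5h$ and $\xi=-2h$. The only relevant
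$v$ is $h$, and both sides equal $4$.

\section{Applications in arbitrary genus}\label{sec:any}

In this section and the next we assume Theorem \ref{thm:genus}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $X$ exhibit $L$ in genus $g$. After attaching a homology cobordism, $\partial X$
is $+1$ surgery on a knot $K$. Surgery on loops representing a basis of $H_1(X)$
makes $H_1(X)=0$ without changing the form. Glue $-X$ to the trace of the surgery
on $K$ and blow up three times. The resulting manifold $M$ has $H_1=0$ and
$b_2^+=1$. A genus $g$ surface for $K$, capped by the core of the 2-handle, has
square 1. Its orthogonal complement, with the sign reversed, has reduced part $L$.
Now apply Theorem \ref{thm:genus}.

For the converse, call the surface $\Sigma$. The sphere shows that its complement
is simply connected. Choose $2g$ simple closed curves which meet at a single point
and cut $\Sigma$ into a disk. They bound generically immersed disks whose interiors
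miss $\Sigma$. Remove all double points among these disks by blowing up. A regular
neighborhood of the union of the disks is then a 4-ball. It meets $\Sigma$ in a
genus $g$ surface bounded by a knot $K$, and the rest of $\Sigma$ is a disk. The
ball and a neighborhood of this disk form the trace of $+1$ surgery on $K$. The
complement of the trace, with reversed orientation, has $H_1=0$ and form
$\cL(C)\oplus\langle+1\rangle^m$ for some $m$.
\end{proof}

Entries $b_i=0$ only contribute diagonal summands to $\cL(C)$, and unimodular
lattices of rank less than 8 are diagonal. So for the rest of this section $C$ is
Cremona reduced, with $C^2=1$, $b_n\geqslant1$ and $n\geqslant8$. Superscripts denote
repeated entries. We will often use that if the last $m$ entries of $C$ equal 1,
then $C-e_n$ and the differences of the corresponding $e_i$ span a root lattice
$\mathsf A_m\subset\cL(C)$.

\begin{lemma}\label{lem:adjoint}
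Write $\gamma=\gamma(C)$ and $p=a-b_1$.
\begin{itemize}
\item[(a)] If $b_3\geqslant2$, then $n\leqslant3\gamma+5$.
\item[(b)] If $b_3=1$ and $p\geqslant3$, then $n\leqslant3\gamma+6$.
\item[(c)] Otherwise $n=4\gamma+4$, and $\cL(C)$ is diagonal or $\Gamma_{4\gamma+4}$.
\end{itemize}
\end{lemma}

\begin{proof}
The adjoint class $C_1=C+\kappa_0=(a-3;b_1-1,\dots,b_n-1)$ satisfies
\[
 C\cdot C_1=2\gamma-2,\qquad C_1^2=4\gamma+4-n,\qquad\gamma(C_1)=C_1^2-\gamma+2 .
\]
Put $c=b_3$. Then
\[
 c\,C_1^2-(c-1)\,C\cdot C_1=(a-3)(a-3c)-\sum_i(b_i-1)(b_i-c).
\]
The summands with $i\geqslant3$ are non-positive. Also
$a-3c\geqslant(b_1-c)+(b_2-c)$ and $a-3\geqslant b_1-1$. So the right side is
non-negative, and $C_1^2\geqslant(1-1/c)(2\gamma-2)$. If $\gamma\leqslant0$ this gives
$n\leqslant6$, which is excluded. If $\gamma\geqslant1$ and $c\geqslant2$ it gives
$C_1^2\geqslant\gamma-1$, which is (a).

In case (b), put $x=b_1-1$ and $y=p-3$. Then
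\[
 \gamma(C_1)=\binom{x+y}2-\binom x2-\binom{b_2-1}2=\binom y2+xy-\binom{b_2-1}2 .
\]
If $x=0$ then $b_2=1$ and this is non-negative. If $x\geqslant1$ it is non-negative
because $b_2-1\leqslant y+1$. Hence $C_1^2\geqslant\gamma-2$, which is (b).

In the remaining case $p=2$ and $C=(\gamma+2;\gamma,1^{4\gamma+3})$. The root
$h-e_1-e_2-e_3$ extends $\mathsf A_{n-1}$ to $\mathsf D_n$. A unimodular lattice
containing $\mathsf D_n$ with finite index is diagonal or $\Gamma_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rank}]
The first statement follows from Theorem \ref{thm:main} and Lemma
\ref{lem:adjoint}. For the second, $3g+6<4g+4$ when $g\geqslant3$. For $g\leqslant2$,
use that the only nonzero reduced lattices of rank at most 12 are $\Gamma_8=E_8$
and $\Gamma_{12}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
It suffices to count the classes $C$ with $n\geqslant10$ and $\gamma(C)\leqslant g$. Let
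$f=(3;1^9)$, and write
\[
 C=b_9f+D-\sum_{i\geqslant10}b_ie_i .
\]
Since $C$ is Cremona reduced, $D$ is a non-negative integer combination of the nine
classes $h$, $(1;1)$, $(2;1^2)$ and $(3;1^j)$ for $3\leqslant j\leqslant8$. These lie in
$\cP$ and pair positively with $f$. Put $s=f\cdot D=f\cdot C\geqslant1$ and
$\tau=\sum_{i\geqslant10}b_i$. From $\kappa_0\cdot C=2\gamma-3$ we get
$\tau=s+2\gamma-3$. Therefore
\[
 1=2b_9s+D^2-\sum_{i\geqslant10}b_i^2\;\geqslant\;b_9(2s-\tau)=b_9(s-2\gamma+3).
\]
It follows that $s\leqslant2g-2$ and $\tau\leqslant4g-5$. There are at most $(2g)^9$
choices for $D$, and $\exp(O(\sqrt g))$ choices for the partition
$(b_i)_{i\geqslant10}$. The equation $C^2=1$ then determines $b_9$.

By the mass formula \cite[Ch.~16]{cs}, there are at least $\exp(c'n^2\log n)$
positive definite unimodular lattices of rank $n$, for some $c'>0$ and all large
$n$. They have distinct reduced parts, and the second statement follows.
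\end{proof}

\section{Genus 3 and 4 applications}\label{sec:low}

By \cite[Ch.~16]{cs}, the nonzero reduced lattices of rank at most 18 are:
\[
\begin{array}{c|ccccccc}
\text{rank}&8&12&14&15&16&17&18\\ \hline
&E_8&\Gamma_{12}&E_7^2&A_{15}&E_8^2,\ \Gamma_{16},\ D_8^2&A_{11}E_6&
A_{17}A_1,\ D_{10}E_7A_1,\ D_6^3,\ A_9^2
\end{array}
\]
We first identify the lattices of the classes that we need.

\begin{lemma}\label{lem:identify}
The following table gives $\cL(C)$.
\[
\begin{array}{l|c|c}
C&\gamma(C)&\cL(C)\\ \hline
(4;1^{15})&3&A_{15}\\
(6;2^7,1^7)&3&E_7^2\\
(6;2^6,1^{11})&4&A_{11}E_6\\
(5;2^2,1^{16})&4&A_{17}A_1\\
(9;3^8,1^8)&4&E_8^2\\
(7;3,2^8,1^7)&4&D_8^2
\end{array}
\]
\end{lemma}

\begin{proof}
An irreducible root lattice in $L\oplus\langle+1\rangle^m$, with $L$ reduced, lies in
one of the two summands. The lattices $\mathsf E_6$ and $\mathsf E_7$ cannot lie in
the second. For $j\geqslant4$, $\mathsf A_j$ can do so only if $m>j$.

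The first three lattices contain $\mathsf A_{15}$, $\mathsf E_7\oplus\mathsf A_7$ and
$\mathsf E_6\oplus\mathsf A_{11}$ with finite index. So they are reduced, and their
ranks identify them. The fourth contains $\mathsf A_{17}\oplus\mathsf A_1$, spanned by
$\mathsf A_{16}$, $h-e_1-e_2-e_3$ and $e_1-e_2$. This root lattice does not embed in
$\langle+1\rangle^{18}$. So the reduced part contains $\mathsf A_{17}$, and it is
$A_{17}A_1$. The fifth class is $3h'-e_9-\dots-e_{16}$, where $h'=(3;1^8)$ has
square 1 and $\cL(h')=E_8$. Its lattice is therefore $E_8\oplus E_8$.

The last lattice contains two orthogonal copies of $\mathsf D_8$. One is spanned by
the differences of $e_2,\dots,e_9$ and $h-e_1-e_2-e_3$. The other is spanned by
$\mathsf A_7$ and $\varrho=(4;2,1^{14},0)$. A vector of square 1 in $\cL(C)$ would lie
in the vector class of the dual of one of these copies. That class is represented
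by half the sum of the two roots at the fork of the Dynkin diagram. These half-sums
are $\frac12(h-e_1)-e_3$ and $\frac12(\varrho+C-e_{16})$, and neither is integral.
So $\cL(C)$ is reduced. It is odd because $C$ is not characteristic, and hence it
is $D_8^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:low}]
In genus 3, Theorem \ref{thm:rank} leaves only the five lattices listed. In genus
4, Lemma \ref{lem:adjoint} leaves the lattices of rank at most 17, the lattice
$\Gamma_{20}$, and those from classes in case (b) with $n=18$ and $\gamma=4$. For
such a class
\[
 4=(p-1)b_1+\binom{p-1}2-\binom{b_2}2,\qquad1\leqslant b_2\leqslant\min(b_1,p-1).
\]
The right side is at least 6 if $p\geqslant4$. For $p=3$ the only solution is
$b_1=b_2=2$. This is the class $(5;2^2,1^{16})$, which gives $A_{17}A_1$.

The lattices $\Gamma_{4j+4}$ are realized by torus knots. For the others, delete the
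entries equal to 1 from the classes in Lemma \ref{lem:identify}. The first five
resulting classes have positive square and are free of base points on del Pezzo
surfaces. The last is $2(3;1^9)+(1;1)$, which has positive square and is free of
base points on a rational elliptic surface. By Bertini's theorem each contains a
smooth connected curve. Blow up points of that curve until its square is 1, and
apply the converse part of Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:brieskorn}]
Both knots have genus 3. The correction term of $-\Sigma(3,4,11)$ is $-2$, which
rules out the even lattice $\Gamma_{16}$ by \cite{os}; see \cite[\S5]{scaduto}. It
remains to realize the lattices. Crossing changes give $E_8$ and $\Gamma_{12}$ for
both knots, and a plumbing gives $\Gamma_{16}$ for the $(2,7)$ torus knot
\cite[\S\S4--5]{scaduto}.

For $A_{15}$ and $E_7^2$ we use cuspidal curves, following \cite{gs}. The quartics
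$F=x^4-y^3z$ and $F=(yz-x^2)^2-xy^3$ define rational curves with one singular
point, of type $(3,4)$ and $(2,7)$ respectively. Blowing up 15 smooth points gives
a curve in the class $(4;1^{15})$. Alternatively, for a general quadratic form $q$
and a general scalar $c$, the surface $w^2=q^2+cF$ is a smooth del Pezzo surface
of degree 2. The curve $w=q$ on it is isomorphic to the quartic and has class
$(6;2^7)$. Blowing up 7 smooth points gives the class $(6;2^7,1^7)$. In each case a
neighborhood of the curve is the trace of $+1$ surgery on the torus knot. Its
complement, with reversed orientation, has $H_1=0$ and the required form.
\end{proof}

\section{Finding a canonical class}\label{sec:canonical}

We now deduce Theorem \ref{thm:genus} from Theorem \ref{thm:pair}. Write
$C=[\Sigma]$. The hyperplanes orthogonal to classes of square $-1$ are locally
finite in the interior of $\cP$. We may therefore choose $\lambda$ in the interior
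of $\cP$, close to $C$, such that pairing with $\lambda$ is injective on $H$ and
\begin{equation}\label{eq:close}
 \varepsilon\in H,\quad\varepsilon^2=-1,\quad\lambda\cdot\varepsilon>0
 \qquad\Longrightarrow\qquad C\cdot\varepsilon\geqslant0 .
\end{equation}
By (S2) and (S4), pairing with $\lambda$ attains its minimum on $\cS$ at a unique
element. Call this element $-\kappa$. By (S3),
\begin{equation}\label{eq:adj}
 C^2+\kappa\cdot C\leqslant2g-2 .
\end{equation}
Define
\[
 \cX=\{\varepsilon\in H:\ \varepsilon^2=\kappa\cdot\varepsilon=-1,\
 \lambda\cdot\varepsilon>0\},
\]
and let $\cK$ be the convex cone generated by $\cP$ and $\cX$. By \eqref{eq:close},
$C$ pairs non-negatively with $\cK$.

\begin{lemma}\label{lem:cone}
We have $\kappa^2=9-n$, and
\begin{equation}\label{eq:RR}
 u\in H,\quad u^2-\kappa\cdot u\geqslant0\qquad\Longrightarrow\qquad
 u\in\cK\ \text{ or }\ \kappa-u\in\cK .
\end{equation}
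\end{lemma}

\begin{proof}
Apply Theorem \ref{thm:pair} with $k_1=k_2=-\kappa$. Its hypothesis is vacuous,
since $-\kappa+2v$ and $-\kappa-2v$ cannot both lie in $\cS$ for $v\neq0$. Together
with (S1) this gives $d(\kappa)=0$. Thus $\kappa^2=9-n$, and
$d(-\kappa+2u)=u^2-\kappa\cdot u$.

Let $\cE=\{u:-\kappa+2u\in\cS\}$. By (S2) it suffices to prove $\cE\subset\cK$. Call
a nonzero element of $\cE$ \emph{irreducible} if it is not the sum of two nonzero
elements of $\cE$. Nonzero elements of $\cE$ pair positively with $\lambda$. By
(S4) and induction on this pairing, each is a sum of irreducible elements.

Let $u$ be irreducible, and write it as $m$ times a primitive class, with
$m\geqslant1$. Since $H$ is unimodular, there is $\xi$ with $\xi\cdot u=-u^2-m$. Take
$k_1=-\kappa$ and $k_2=-\kappa+2u$. The only nonzero $v$ with $v\in\cE$ and
$u-v\in\cE$ is $u$, and $u\cdot(u+\xi)=-m<0$. Theorem \ref{thm:pair} gives
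\[
 2u^2+2m\;\geqslant\;u^2-\kappa\cdot u\;\geqslant\;0 .
\]
If $u^2\geqslant0$ then $u\in\cP$. Otherwise $m^2\leqslant-u^2\leqslant m$. This forces
$u^2=-1$ and $\kappa\cdot u=-1$, so $u\in\cX$.
\end{proof}

The next step imitates the contraction of $(-1)$-curves on an algebraic surface.

\begin{lemma}\label{lem:contract}
There are pairwise orthogonal $\varepsilon_1,\dots,\varepsilon_r\in\cX$ whose
orthogonal complement $H_0$ has rank $n_0+1\leqslant10$, and such that orthogonal
projection maps $\cK$ into $\cP_0=\cP\cap(H_0\otimes\R)$.
\end{lemma}

\begin{proof}
If $\cX$ is nonempty, choose $\varepsilon\in\cX$ with $\lambda\cdot\varepsilon$
minimal. Let $\pi$ be the projection to $H'=\varepsilon^\perp$. Define $\cP'$,
$\cX'$ and $\cK'$ from $H'$, $\kappa'=\pi(\kappa)=\kappa-\varepsilon$ and
$\pi(\lambda)$. Then $\pi(\cP)\subset\cP'$, $\cX'\subset\cX$, and
$(\kappa')^2=9-(n-1)$.

We claim $\pi(\cK)\subset\cK'$. Let $\delta\in\cX$ and $m=\delta\cdot\varepsilon$. If
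$m=0$ then $\delta\in\cX'$. If $m\geqslant1$, then $\pi(\delta)=\delta+m\varepsilon$ has
square $m^2-1\geqslant0$ and pairs positively with $\lambda$, so it lies in $\cP'$.
If $m\leqslant-1$, then $\delta-\varepsilon$ has square $-2-2m\geqslant0$, and it pairs
non-negatively with $\lambda$ by the choice of $\varepsilon$. So
$\delta-\varepsilon\in\cP$ and again $\pi(\delta)\in\cP'$. This proves the claim.

It follows that \eqref{eq:RR} holds in $H'$. Repeat the construction until the set
$\cX$ is empty. We arrive at $H_0$ and $\kappa_*=\kappa-\sum\varepsilon_i$, with
$\kappa_*^2=9-n_0$, such that \eqref{eq:RR} holds in $H_0$ with the cone $\cP_0$.

Suppose $n_0\geqslant10$. Then $\kappa_*^2<0$. Rational rays are dense in the
boundary of $\cP_0$, so there is $f\in H_0\cap\cP_0$ with $f^2=0$ and
$\kappa_*\cdot f<0$. Choose $u_0\in H_0$ with $u_0\cdot f=0$ and $u_0^2<0$. For large
$j$ the class $u=u_0+jf$ satisfies $u^2-\kappa_*\cdot u\geqslant0$. But $u^2<0$ and
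$(\kappa_*-u)\cdot f<0$, so neither $u$ nor $\kappa_*-u$ lies in $\cP_0$. This is a
contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:genus}]
We first find a standard basis of $H$, and a Cremona reduced class $x\in H_0\cap\cP$
with $x^2>0$ and $\kappa_0\cdot x\leqslant0$. If $H_0$ is odd, diagonalize it and take
$x=h$. Otherwise $r\geqslant1$, and $H_0$ is $U$ or $U\oplus(-E_8)$, where $U$ is the
hyperbolic plane. Let $x$ be the class of square 2 in $U\cap\cP$. Under
$U\oplus\langle-1\rangle\cong\langle1\rangle\oplus\langle-1\rangle^2$ it becomes
$(2;1,1)$, which settles the case $H_0=U$. In the last case, use in addition the
isometry $\langle1\rangle\oplus(-E_8)\cong\langle1\rangle\oplus\langle-1\rangle^8$ that
takes a generator of the first summand to $(3;1^8)$. Then $x=(6;2^8,1^2)$ and
$\kappa_0\cdot x=0$.

Let $W$ be the group generated by reflections in the simple roots
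\[
 h-e_1-e_2-e_3,\qquad e_1-e_2,\ \dots,\ e_{n-1}-e_n,\qquad e_n .
\]
A class is Cremona reduced exactly when it pairs non-negatively with these roots.
Every class in the interior of $\cP$ is $W$-equivalent to such a class, cf.\
\cite{lili}. So there is $w\in W$ such that $C$ is Cremona reduced in the basis
$w(h),w(e_i)$. The canonical class of that basis is $y=w(\kappa_0)$. Since
$-\kappa_0$ pairs non-negatively with the simple roots, $\kappa_0-y$ is a
non-negative combination of them \cite[Prop.~3.12]{kac}. Hence
$y\cdot x\leqslant\kappa_0\cdot x\leqslant0$.

By \eqref{eq:adj}, it remains to show $y\cdot C\leqslant\kappa\cdot C$. The integral
class $u=(\kappa-y)/2$ has $u^2-\kappa\cdot u=(y^2-\kappa^2)/4=0$, so \eqref{eq:RR}
applies. If $u\in\cK$, then $u\cdot C\geqslant0$ and we are done.

Otherwise $\kappa+y\in\cK$. Write $y=y_0+\sum y_i\varepsilon_i$, with $y_0\in H_0$
and all $y_i$ odd. By Lemma \ref{lem:contract}, $\kappa_*+y_0\in\cP_0$. Moreover
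\[
 y_0^2=9-n+\sum y_i^2\;\geqslant\;9-n_0=\kappa_*^2\;\geqslant\;0,
\]
and $y_0\cdot x\leqslant0$, so $-y_0\in\cP_0$. Thus $\kappa_*$ is the sum of the two
elements $\kappa_*+y_0$ and $-y_0$ of $\cP_0$. It follows that $\kappa_*\in\cP_0$ and
$\kappa_*^2\geqslant y_0^2$, which forces $y_i=\pm1$ for all $i$. Using
\eqref{eq:close} we conclude
\[
 y\cdot C\;\leqslant\;\sum\varepsilon_i\cdot C\;\leqslant\;
 \kappa_*\cdot C+\sum\varepsilon_i\cdot C=\kappa\cdot C.\qedhere
\]
\end{proof}

\section{Counting split monopoles}\label{sec:monopoles}

This section proves Theorem \ref{thm:pair}. Fix $k_1$, $k_2$ and $\xi$ as in its
statement, and set
\[
 e=d(k_1)+d(k_2),\qquad\nu=\tfrac12\big(e-\xi\cdot(k_1-k_2)\big)\in\Z .
\]
We assume $\nu\geqslant1$ and derive a contradiction. We will construct a compact
moduli space whose singular locus is made of products of two Seiberg--Witten
moduli spaces. The links of these products sum to zero in homology, but exactly
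one of them will have a nonzero characteristic number.

\subsection{The equations}

Fix a metric on $M$, with self-dual harmonic form $\omega$. Fix spinor bundles
$W^\pm$ with $c_1(W^+)=k_1$, a spin$^c$ connection, and Clifford multiplication
$\rho$. Let $N$ be a Hermitian line bundle, and for $\ell\geqslant0$ let $E_\ell$ be a
Hermitian bundle of rank 2, with
\[
 c_1(N)=\xi+\tfrac12(k_2-k_1),\qquad c_1(E_\ell)=-\xi,\qquad c_2(E_\ell)=-\ell .
\]
A \emph{configuration} on $E=E_\ell$ consists of a number $t\in[-\frac12,\frac12]$,
unitary connections $A$ on $E$ and $B$ on $N$, and a pair
$\Phi=(\Phi_1,\Phi_2)$ of sections of $W^+\otimes E$ and $W^+\otimes E\otimes N$. We
use the Sobolev class $L^p_1$, with $p>4$. The gauge group consists of all unitary
automorphisms $(g,z)$ of $(E,N)$.

Let $\mu(\Phi_j)$ be the component of $\Phi_j\Phi_j^*$ in
$i\mathfrak{su}(W^+)\otimes i\mathfrak u(E)$. Put $\Omega=\pm\rho(i\omega)$, and
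\begin{gather*}
 \bF=\big(\rho(F_A^+),\ \rho(F_B^+)\big),\qquad
 \zeta_t=\big(\Omega\otimes1,\ (1+t)\Omega\big),\\
 \bm(\Phi)=\big(\mu(\Phi_1)+\mu(\Phi_2),\ \operatorname{tr}_E\mu(\Phi_2)\big).
\end{gather*}
The sign of $\Omega$ is chosen so that, in the Seiberg--Witten equation
$\rho(F^+)=\mu(\Psi)-r\Omega$, large $r$ gives the chamber of $\SW^+$. With $D$ the
pair of coupled Dirac operators, our equations are
\begin{equation}\label{eq:main}
 \bF=\bm(\Phi)-r\zeta_t,\qquad D\Phi=0 .
\end{equation}

\begin{lemma}\label{lem:algebra}
Let $\phi=(\phi_1,\phi_2)$ be a pair of spinors at a point of $M$.
\begin{itemize}
\item[(a)] $|\phi|^2\leqslant c\,|\bm(\phi)|$ for a universal constant $c$.
\item[(b)] If $\Omega\neq0$ at this point and $\bm(\phi)=\zeta_t$, then $t=0$, and the
images of $\phi_1,\phi_2\colon(W^+)^*\to E$ are two orthogonal lines.
\end{itemize}
\end{lemma}

\begin{proof}
Trivialize $N$ at the point. Choose a basis of $W^+$ in which
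$\Omega=\frac12\operatorname{diag}(s,-s)$ with $s\geqslant0$, and write
$\phi_j=(a_j,b_j)\in E\oplus E$. Let $\mathsf a=(a_1\ a_2)$ and
$\mathsf b=(b_1\ b_2)$, regarded as $2\times2$ matrices. The equation
$\bm(\phi)=\zeta_t$ reads
\[
 \mathsf{aa}^*-\mathsf{bb}^*=s\cdot1,\qquad\mathsf{ab}^*=0,\qquad
 |a_2|^2-|b_2|^2=(1+t)s,\qquad\langle a_2,b_2\rangle=0 .
\]
If $s>0$ then $\mathsf a$ is invertible, so $\mathsf b=0$ and $\mathsf a/\sqrt s$ is
unitary. This gives (b). If $s=0$, then $\mathsf a$ and $\mathsf b$ have the same
image, which has dimension at most 1 because $\mathsf{ab}^*=0$. The last two
equations give $a_2=b_2=0$, and then the first two give $a_1=b_1=0$. Now (a)
follows by homogeneity.
\end{proof}

Let $V_j\subset E$ be the smallest $A$-parallel subbundle such that $\Phi_j$ takes
values in $W^+\otimes V_j$, tensored with $N$ when $j=2$. Call a configuration
\emph{admissible} if $|t|<\frac12$, both $V_j$ are nonzero, and $V_1+V_2=E$. Call an
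admissible configuration \emph{split} if $V_1\perp V_2$.

If $(g,z)$ fixes a configuration, then $z$ is constant, and $g$ acts as $1$ on
$V_1$ and as $z^{-1}$ on $V_2$. So a split configuration has a circle as its
stabilizer, and every other admissible configuration has trivial stabilizer.

A split configuration has $E=V_1\oplus V_2$. Its \emph{type} is the class
$v=c_1(V_1)$. The spin$^c$ structures $W\otimes V_1$ and $W\otimes V_2\otimes N$ have
classes $k_1+2v$ and $k_2-2v$, and
\begin{equation}\label{eq:level}
 \ell=v\cdot(v+\xi).
\end{equation}

\begin{lemma}\label{lem:large}
There is a constant $c$, independent of $r$ and $\ell$, such that for large $r$
every solution of \eqref{eq:main} is admissible and satisfies
$\|\bF\|_{L^2}^2\leqslant cr$.
\end{lemma}

\begin{proof}
The Weitzenb\"ock formula gives
$\langle\bF,\bm(\Phi)\rangle_{L^2}\leqslant c\|\Phi\|^2_{L^2}$. By \eqref{eq:main} the
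left side is $\|\bF\|^2_{L^2}+r\langle\bF,\zeta_t\rangle_{L^2}$. Since $\omega$ is
closed, the last pairing is bounded in terms of $c_1(E)\cdot[\omega]$ and
$c_1(N)\cdot[\omega]$. By Lemma \ref{lem:algebra}(a), $|\Phi|^2\leqslant c(|\bF|+r)$.
The estimate follows.

Now take a sequence of solutions with $r\to\infty$. In a fixed closed ball on which
$\omega\neq0$, choose points where $|\bF|\leqslant c\sqrt r$. The values of
$\Phi/\sqrt r$ at these points subconverge to a solution of $\bm(\phi)=\zeta_t$. By
Lemma \ref{lem:algebra}(b), the solutions along this subsequence are eventually
admissible.
\end{proof}

\subsection{Perturbations and compactness}

We use a spinor version of the holonomy perturbations of Kronheimer
\cite[\S3]{kronheimer}. Let $(f_s)_{s\in[0,1]}$ be an isotopy of $M$ starting at the
identity, and let $\beta$ be a smooth section of $(W^+)^*$. Define $\sigma(x)$ to be
the parallel transport of $\beta(\Phi_j)(f_1(x))$ back along the path $f_s(x)$. This
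is a section of $E$ if $j=1$, and of $E\otimes N$ if $j=2$. It depends smoothly and
equivariantly on the configuration, in the $C^0$ topology. Every smooth path is
a track of an isotopy, so these sections span $V_1$ and $V_2\otimes N$ at every
point.

A \emph{basic perturbation} is a term $P(\sigma_1,\dots,\sigma_m)$ added to the right
sides of \eqref{eq:main}. Here $P$ is a smooth, compactly supported,
fibre-preserving map into the bundle where the equations take their values, and
is equivariant for $U(2)\times U(1)$ on each fibre. The same $P$ makes sense for all
$\ell$. A basic perturbation is uniformly bounded, and its derivative is a compact
operator $L^p_1\to L^p$. We distinguish two kinds.

A \emph{primary} perturbation is a finite sum of basic ones. At a split
configuration, every smooth section fixed by the stabilizer is the value of a
primary perturbation. For instance, suppose $\sigma_1,\dots,\sigma_m$ span $V_1$
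everywhere. Then a section $\psi$ of $W^-\otimes V_1$ equals
$\sum_i\psi_i\otimes\sigma_i$, where
$\psi_i=\langle\psi,\sigma_i\rangle/\sum_j|\sigma_j|^2$ is a section of $W^-$. The other
components are treated in the same way, using $\sigma_i\sigma_i^*$ for the curvature
of $E$, and invariant cutoff functions make the support compact. By these formulas,
a compact continuous family of smooth configurations and sections can be handled
with one finite set of $\sigma_i$, with coefficients that vary continuously and
depend linearly on the section.

For \emph{secondary} perturbations, consider the $P$ that vanish whenever all
arguments coming from $\Phi_1$ are orthogonal to all arguments coming from
$\Phi_2$. Choose a countable dense family of basic perturbations of this form. A
secondary perturbation is a series in this family with coefficients in a weighted
$\ell^1$ space. The weights grow so quickly that the series converges uniformly,
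and its derivatives converge on $C^0$-bounded sets. Secondary perturbations vanish
at split configurations. At any other admissible configuration their values are
dense in $L^p$. Indeed, at each point of $M$ some tuple $(\sigma_i)$ lies on a free
orbit outside the orthogonal locus, and $P$ can be prescribed freely there.

Say that a sequence of configurations converges \emph{weakly} if the numbers $t$
converge and, after bundle isomorphisms, the fields converge in $L^p_1$ on compact
subsets of the complement of a finite set.

\begin{lemma}\label{lem:compact}
Fix $r$. Consider a sequence of solutions on the bundles $E_\ell$, $\ell\geqslant0$,
whose perturbations converge in the sum of a finite-dimensional space of primary
perturbations and the space of secondary ones. Then a subsequence, on a fixed
$E_\ell$, converges weakly to a solution on some $E_{\ell'}$ with
$\ell'\geqslant\ell$. If $\ell'=\ell$, it converges on all of $M$. In every case the
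connections $\det A$ and $B$ converge on all of $M$, in Coulomb gauge.
\end{lemma}

\begin{proof}
This is Uhlenbeck's compactness argument, as in \cite{fl1} and
\cite[\S3]{kronheimer}. We check the two points which depend on our equations.

First, $\Phi$ is uniformly bounded. The perturbations are bounded, so
$|D\Phi|\leqslant c$, and
$\langle\bF,\bm(\Phi)\rangle\geqslant c^{-1}|\Phi|^4-c$ by Lemma
\ref{lem:algebra}(a). Pairing the Weitzenb\"ock formula with $|\Phi|^{2j}\Phi$ gives
\[
 \int|\Phi|^{2j}\Big((1+j)\big|d|\Phi|\big|^2+|\Phi|^4\Big)\;\leqslant\;
 c\,(1+j)\int|\Phi|^{2j}\qquad(j\geqslant0).
\]
The case $j=0$ bounds $\Phi$ in $L^4$, and Moser iteration bounds it in $L^\infty$.
Hence $\bF$ is bounded in $L^\infty$. By the Chern--Weil formula, $\ell$ and the
$L^2$ norms of the curvatures are bounded. Away from a finite set $S$ where the
curvature concentrates, Coulomb gauges \cite{u1} give local $L^p_1$ bounds. So a
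subsequence converges in $C^0$ on compact subsets of $M\setminus S$. For the abelian
connections the bounds are global.

Second, the perturbation terms converge. For a given isotopy, the points whose
tracks meet $S$ form a set of measure zero. So each $\sigma$ converges almost
everywhere, and the perturbation terms converge in $L^p$ by dominated convergence.
The fields therefore converge in $L^p_1$ away from $S$, and the limit solves the
equations there.

The limit has finite energy and bounded $\Phi$ and $\bF$. It extends over $S$ by
\cite{u2} and elliptic regularity. Since $\bF$ does not concentrate, $c_2$ drops by
a positive integer at each point of concentration.
\end{proof}

Fix a large $r$. We add to the first equation in \eqref{eq:main} a small constant
perturbation $\eta=(\eta_1\otimes1,\eta_2)$, where $\eta_1,\eta_2$ are smooth sections
of $i\mathfrak{su}(W^+)$. For split configurations of type $v$ the curvature
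equations become
\begin{align*}
 \rho(F^+_{V_1})&=\mu(\Phi_1)-r\Omega+\eta_1,\\
 \rho(F^+_{V_2\otimes N})&=2\mu(\Phi_2)-r(2+t)\Omega+\eta_1+\eta_2,\\
 \rho(F^+_{V_2\otimes N^*})&=rt\,\Omega+\eta_1-\eta_2 .
\end{align*}
Since $b_1=0$ and $b_2^+=1$, the third equation determines $t$, and a connection up
to gauge, and it does so transversely. The first two, with the Dirac equations, are
Seiberg--Witten equations. So for generic $\eta$, the space $R_v$ of split solutions
of type $v$, if nonempty, is a product of regular Seiberg--Witten moduli spaces
\[
 R_v=M(k_1+2v)\times M(k_2-2v),\qquad e_v:=\dim R_v=d(k_1+2v)+d(k_2-2v).
\]
By Lemmas \ref{lem:large} and \ref{lem:compact}, for small $\eta$ there are only
finitely many types with $\ell\geqslant0$ and $R_v\neq\emptyset$. For these, both classes
have pairing $O(\sqrt r)$ with $[\omega]$. So both factors are moduli spaces in the
chamber of $\SW^+$. For $v=0$ the third equation gives $t=O(1/r)$. Hence $R_0$ is
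the full product $M(k_1)\times M(k_2)$ in this chamber.

Let $\Pi$ be a finite-dimensional space of primary perturbations, and let
$\mathfrak q$ be a secondary one. Define $\cM(\Pi)$ to be the space of pairs
consisting of $\pi\in\Pi$ and a gauge equivalence class of admissible solutions, on
any $E_\ell$ with $\ell\geqslant0$, for the perturbation $\eta+\pi+\mathfrak q$. We give
it the topology of weak convergence. It is obtained from the usual Uhlenbeck space
by forgetting the bubble points.

The sections $\sigma$ converge almost everywhere under weak convergence. So
admissibility is an open condition, and the split locus is closed in $\cM(\Pi)$.
By Lemma \ref{lem:compact}, $\cM(\Pi)$ is locally compact and metrizable. By Lemmas
\ref{lem:large} and \ref{lem:compact}, \emph{the space $\cM(0)$ is compact when $\eta$
and $\mathfrak q$ are small}. Abelian connections with bounded $F^+$ do not bubble,
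so on the split locus the type is locally constant and the topology is the usual
one.

Let $Y(\Pi)\subset\cM(\Pi)$ be the non-split part, and $Y_\ell(\Pi)$ its stratum on
$E_\ell$.

\begin{lemma}\label{lem:dim}
For generic $\mathfrak q$, each $Y_\ell(\Pi)$ is an orientable manifold of dimension
\[
 e+2\nu-1-4\ell+\dim\Pi,
\]
and $0$ is a regular value of its projection to $\Pi$.
\end{lemma}

\begin{proof}
The values of secondary perturbations are dense, so the Sard--Smale theorem
applies, both to $\Pi$ and to $\{0\}$. Orientability follows from \cite{donaldson},
since the Dirac operators are complex linear.

We compute the index at a split configuration of type $0$. The part of the
deformation operator fixed by the stabilizer, including the variable $t$, has
index $e-1$. On the remaining part the stabilizer acts with weights $\pm1$, and we
use this action to define a complex structure. Up to compact terms this part is a
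sum of three operators. They are the anti-self-duality operator on
$V_1\otimes V_2^*$, of complex index $-\xi^2-2$, and the Dirac operators for the
classes $k_1-2\xi$ and $k_2+2\xi$. The Dirac operator for $k$ has complex index
$d(k)/2+1$. So the total complex index is
\[
 -\xi^2-2+\Big(\frac{d(k_1)}2+1+\frac{\xi^2-\xi\cdot k_1}2\Big)
 +\Big(\frac{d(k_2)}2+1+\frac{\xi^2+\xi\cdot k_2}2\Big)=\nu .
\]
Raising $\ell$ by one lowers the real index of the anti-self-duality operator by 8,
and raises that of each of the two Dirac operators by 2.
\end{proof}

We need two cohomology classes. Put $\det A$ and $B$ in Coulomb gauge, and divide
only by the gauge transformations with $\det g=z=1$. The resulting space carries a
continuous action of the torus of constants $(\det g,z)$, with quotient $\cM(\Pi)$.
The action is free over $Y(\Pi)$. Over the split locus the stabilizer is the circle
$\det g\cdot z=1$. So the characters $z$ and $\det g\cdot z$ define line bundles, with
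Chern classes
\[
 \theta\in H^2(Y(\Pi)),\qquad U\in H^2(\cM(\Pi)).
\]
On $R_v$, the character $\det g\cdot z$ is the one for $V_1\otimes(V_2\otimes N)$.
Hence $U|_{R_v}=\pm(U_1+U_2)$, where $U_1$ and $U_2$ are the usual degree 2 classes on
the two Seiberg--Witten moduli spaces.

\subsection{Local contributions}

We use \v Cech cohomology and Borel--Moore homology with rational coefficients
\cite{bredon}. The complement of $Y_0(\Pi)$ in $Y(\Pi)$ is closed, and has
codimension at least 4 by Lemma \ref{lem:dim}. So the fundamental class of
$Y_0(\Pi)$ extends uniquely to a Borel--Moore class $[Y(\Pi)]$. Set
\[
 Z(\Pi)=\theta^{\nu-1}\cap[Y(\Pi)]\in H^{\BM}_{e+1+\dim\Pi}(Y(\Pi)).
\]

Let $R_v(\Pi)$ be the set of split solutions of type $v$ in $\cM(\Pi)$ at which the
equations for split configurations, with $\pi$ allowed to vary, are transverse. It
does not depend on $\mathfrak q$. It is an oriented manifold of dimension
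$e_v+\dim\Pi$, and it is open in the split locus. Therefore $Y(\Pi)\cup R_v(\Pi)$ is
locally compact and contains $R_v(\Pi)$ as a closed subset. The boundary map of
this pair takes $Z(\Pi)$ to a class in $H^{\BM}_{e+\dim\Pi}(R_v(\Pi))$. Denote its
Poincar\'e dual by
\[
 \alpha_v(\Pi)\in H^{e_v-e}(R_v(\Pi)).
\]
Note that $R_v(0)=R_v$. The \emph{contribution} of the type $v$ is the number
\[
 I_v=\big\langle U^{e/2}\alpha_v(0),\,[R_v]\big\rangle .
\]
We will not compute $\alpha_v$ for $v\neq0$. We only need that it extends over
larger families.

\begin{lemma}\label{lem:natural}
With compatible orientations, $\alpha_v(\Pi)$ restricts to $\alpha_v(0)$ on $R_v$.
\end{lemma}

\begin{proof}
For a locally compact space $T$ with a map to $\Pi$, let $T_0$ be the fibre over
$0$. Cap product with the pullback of the generator of
$H^{\dim\Pi}(\Pi,\Pi\setminus0)$ defines a map
\[
 H^{\BM}_j(T)\to H^{\BM}_{j-\dim\Pi}(T_0).
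\]
Up to the usual signs, it commutes with cap products, restriction to open sets and
boundary maps. By Lemma \ref{lem:dim} it takes $[Y(\Pi)]$ to $[Y(0)]$, as can be
checked on the top stratum. So it takes the boundary of $Z(\Pi)$ to the boundary of
$Z(0)$. Finally, $R_v$ is a regular fibre of $R_v(\Pi)\to\Pi$, so for $T=R_v(\Pi)$
this map is Poincar\'e dual to restriction.
\end{proof}

\begin{lemma}\label{lem:bound}
If $k_1+2v$ or $k_2-2v$ is not in $\cS$, then there is a space $\Pi$ such that
$[R_v]$ is zero in the ordinary rational homology of $R_v(\Pi)$.
\end{lemma}

\begin{proof}
Let $\cB_v$ be the space of split configurations of type $v$ modulo gauge. Since
both spinors are nonzero, it is a Banach manifold with the weak homotopy type of
$\CP^\infty\times\CP^\infty$. The class of $R_v$ in its homology is
$\pm\SW^+(k_1+2v)\,\SW^+(k_2-2v)$ times a product of linear subspaces, and this is
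zero. So there is a finite complex $Q\supset R_v$, in which $[R_v]$ is rationally
null-homologous, and a map $q\mapsto y_q$ from $Q$ to $\cB_v$ extending the
inclusion. We may take this to be a continuous family of smooth configurations.

The amount by which $y_q$ fails to solve the equations is a smooth section fixed by
the stabilizer. So there is a continuous family of primary perturbations $\pi_q$,
zero for $q\in R_v$, such that $y_q$ solves the equations perturbed by
$\eta+\pi_q$. Since $Q$ is compact, there is a finite-dimensional space $\Pi_1$ of
primary perturbations whose values span the cokernels of the linearized split
equations at all $(y_q,\pi_q)$. The linearizations, augmented by $\Pi_1$, then have
a continuous family of right inverses.

Apply to the coefficients of $\pi_q$ a linear operator of finite rank which
approximates them closely in $C^0$. This gives perturbations $\pi'_q$ in a
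finite-dimensional space $\Pi_2$, still zero for $q\in R_v$. The pairs
$(y_q,\pi_q')$ are approximate solutions, with error as small as we like. The
implicit function theorem corrects them, continuously in $q$, to transverse split
solutions with perturbations in $\Pi=\Pi_1+\Pi_2$. The correction vanishes for
$q\in R_v$. We have extended the inclusion $R_v\subset R_v(\Pi)$ over $Q$, which
proves the lemma.
\end{proof}

\begin{lemma}\label{lem:top}
$I_0=\pm\binom{e/2}{d(k_1)/2}\,\SW^+(k_1)\,\SW^+(k_2)$.
\end{lemma}

\begin{proof}
By \eqref{eq:level}, $R_0$ lies on the bundle $E_0$. The union of the strata with
$\ell>0$ is closed, so a neighborhood of $R_0$ in $\cM(0)$ is an ordinary moduli
space, described by Kuranishi models.

The split equations are transverse along $R_0$, and the normal operator has complex
index $\nu$. So near a point of $R_0$, the moduli space is the quotient by the circle
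of the zero set of an equivariant map
\[
 \R^e\times\C^{j}\to\C^{j-\nu}
\]
defined near the origin, for some $j\geqslant\nu$. The circle acts by scalars on the
complex factors, and the map is transverse to zero away from $\R^e\times0$. The link
in a normal slice is thus the zero set of a section of $\mathcal O(1)^{j-\nu}$ over
$\CP^{j-1}$. The class $\theta$ restricts to a generator of $H^2(\CP^{j-1};\Z)$. Hence
$\theta^{\nu-1}$ evaluates to $\pm1$ on the link.

Over the connected space $\cB_0$, the determinant line of the full problem is that
of the split problem times the determinant line of a complex operator. So the sign
is the same at all points of $R_0$, when $R_0$ has the product orientation. Thus
$\alpha_0(0)=\pm1$, and
\[
 I_0=\pm\big\langle(U_1+U_2)^{e/2},[M(k_1)\times M(k_2)]\big\rangle .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pair}]
Choose $r$ and $\eta$ as above. Let $v\neq0$ be one of the finitely many types that
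appear in $\cM(0)$. By \eqref{eq:level} we have $v\cdot(v+\xi)\geqslant0$. By the
hypothesis of the theorem, one of $k_1+2v$ and $k_2-2v$ is not in $\cS$. Let $\Pi$ be
the sum of the spaces given by Lemma \ref{lem:bound} for all such $v$. Then choose
$\mathfrak q$ small and generic.

For $v\neq0$, the class $U^{e/2}\alpha_v(0)$ extends over $R_v(\Pi)$ by Lemma
\ref{lem:natural}, and $[R_v]$ is null-homologous there. Hence $I_v=0$.

On the other hand, $\cM(0)$ is compact, and it is the disjoint union of $Y(0)$ and
the $R_v$. By exactness of
\[
 H^{\BM}_{e+1}(Y(0))\longrightarrow\bigoplus_vH_e(R_v)\longrightarrow H_e(\cM(0)),
\]
the boundary of $Z(0)$ is zero in the homology of $\cM(0)$. The class $U$ is defined
on all of $\cM(0)$, so $\sum_vI_v=0$. We conclude that $I_0=0$. This contradicts
Lemma \ref{lem:top}, since $k_1,k_2\in\cS$. Therefore $\nu\leqslant0$, which is the
asserted inequality.
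\end{proof}

\end{document}
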